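\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{hyp}[thm]{HYPOTHESIS}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}

\newcommand{\e}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\G}{\Gamma}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\mS}{{\mathbb S}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{abstract}
We study continuous flows on the $3$-sphere, with no assumption of differentiability. The main result is that every such flow has an orbit which is not dense. This proves Gottschalk's conjecture in its original topological form. The proof twists a smooth model of a minimal flow along the boundary of a small transverse disc, and codes the orbits created by the twist with a finite graph. The linking numbers of the cycles of this graph yield either
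(1) a Reeb flow with no unknotted periodic orbit, or
(2) two contact structures of opposite signs, transverse to one volume-preserving flow.
Neither exists on the $3$-sphere.
\end{abstract}

\title{The three-sphere is not a minimal set}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}\label{sec-intro}

In this paper we consider arbitrary continuous flows on $\mS^3$. A flow is \emph{minimal} if all of its orbits are dense. Gottschalk's conjecture asserts that $\mS^3$ carries no minimal continuous flow \cite{Gottschalk1958,CG1963}. One cannot prove it by finding a periodic orbit, as the examples of K.~Kuperberg show \cite{Kuperberg1994}. The analogous statement for maps is false, since $\mS^3$ has minimal diffeomorphisms \cite{FH1977}.

The closest earlier results concern smooth conservative flows. Taubes showed that a volume-preserving flow on $\mS^3$ with non-zero helicity is not uniquely ergodic \cite{Taubes2009}. Fish and Hofer showed that the Hamiltonian flow on a smooth compact regular energy level in $\mR^4$ is not minimal \cite{FH2023}, and Cristofaro-Gardiner and Prasad found many closed invariant sets in such flows \cite{CGP2024}. A proof for continuous vector fields was claimed in the preprint \cite{V2011}. The later literature, including \cite{FH2023}, treats the conjecture as open, and we make no use of that preprint.

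\begin{thm}\label{thm-main1}
Every continuous flow on $\mS^3$ has an orbit which is not dense.
\end{thm}

\begin{cor}\label{cor-main}
Let $M$ be a closed connected $3$-manifold with finite fundamental group. Then every minimal set of every continuous flow on $M$ has topological dimension at most $2$.
\end{cor}

The bound is sharp, as there are analytic flows on $\mS^3$ whose minimal sets all have dimension $2$ \cite{Kuperbergs1996}.

Minimality does not survive smoothing, so Theorem~\ref{thm-main1} would not follow from its special case for differentiable flows. What we prove instead is an obstruction which involves only orbit segments of bounded length. It says that no small transverse disc can meet every orbit while every return to that disc passes through all the cells of a fine grid.

\begin{thm}\label{thm-main2}
No smooth non-singular vector field on $\mS^3$ satisfies Hypotheses~\ref{hyp-grid}, \ref{hyp-return} and \ref{hyp-volume}.
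\end{thm}

Our construction resembles one of Hurder and Rechtman \cite{HR2018}. They change an aperiodic Kuperberg flow in its insertion region, and read off the new recurrence from the returns to a transverse rectangle. It takes the form of horseshoes, which bring many periodic orbits. Here we change a minimal flow. The change is a twist along the boundary of a small disc, and the orbits which stay in the twisting region are coded by a finite graph $\G$. Whether the twisted flow is a Reeb flow then becomes a finite system of linear inequalities. If the system has no solution, the dual system has one, and it produces a contact structure of the opposite sign. No theorem of \cite{HR2018} is needed.

Several ideas are borrowed. Flux tubes and the averaging criterion for contact type come from Sullivan \cite{Sullivan1976} and McDuff \cite{McDuff1987}. Discs in general position with a flow are the flow-spines of Ishii \cite{Ishii1986}. Foliations with holes are due to Thurston \cite{Thurston1976}. Their linear perturbation, and the symplectic filling at the end of the proof, follow Eliashberg and Thurston \cite{ET1998}. The passage from linking numbers to transverse surfaces is in the spirit of Fried \cite{Fried1982} and Ghys \cite{Ghys2009}, and Lemma~\ref{lem-giroux} is an argument of Giroux \cite{Giroux1991}. The three deep results which we quote are Theorems~\ref{thm-hwz}, \ref{thm-novikov} and \ref{thm-os}.

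Section~\ref{sec-models} states the hypotheses and obtains them from a minimal flow. Section~\ref{sec-singular} constructs foliations and contact forms which are singular only along one long orbit segment. Section~\ref{sec-graph} introduces the graph $\G$ and the two alternatives. The first is excluded in Section~\ref{sec-reeb}. The second gives a transverse surface in Section~\ref{sec-surface} and a contact structure in Section~\ref{sec-contact}, where the proofs are completed.

\section{Construction of smooth models}\label{sec-models}

Smooth means $C^\infty$. A \emph{flow box} is an embedded product $D\times[a,b]$, with $D$ a compact disc, in which the flow is translation in the last coordinate $t$. Fix a smooth non-decreasing function $g$ with $g(t)=0$ for $t\leq -1/2$ and $g(t)=1$ for $t\geq 1/2$.

\subsection{The hypotheses}\label{subsec-hyp}

Let $X$ be a smooth non-singular vector field on $\mS^3$.

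\begin{hyp}[Grid]\label{hyp-grid}
There are a smooth flow box $B=Q\times[-6,6]$, where $Q=[0,m]^2$ is divided into unit squares, and a smooth function $F$ on $\mS^3$, such that:
\begin{itemize}
\item[(G1)] $XF=1$ outside a compact subset of the interior of $B'=Q'\times[-1,1]$, where $Q'=[3,m-3]^2$;
\item[(G2)] $|F(x,t)-F(x',t)|<1/2$ if $x,x'$ lie in one closed unit square and $1\leq|t|\leq 6$.
\end{itemize}
\end{hyp}

An orbit segment \emph{crosses the grid} if, for each unit square $q$, it contains $\{z\}\times[-6,6]$ for some $z\in\intr q$.

\begin{hyp}[Return]\label{hyp-return}
There are a smooth flow box $W=V^+\times[-3,3]$, disjoint from $B$, on which $F-t$ is constant, and a smooth closed disc $V_0\subset\intr V^+$, such that:
\begin{itemize}
\item[(R1)] every forward orbit meets $\intr V_0\times\{0\}$;
\item[(R2)] every orbit segment from the top of $W$ to the bottom of $W$ crosses the grid.
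\end{itemize}
\end{hyp}

We identify $V^+$ with $V^+\times\{0\}$. By compactness, (R1) implies that every sufficiently long orbit segment meets $\intr V_0$.

\begin{hyp}[Volume]\label{hyp-volume}
There is a nowhere vanishing closed $2$-form $\omega$ with $\iota_X\omega=0$.
\end{hyp}

Write $\omega=d\lambda_0$. Whenever an orientation of $\mS^3$ has been chosen, we fix the signs of $\omega$ and $\lambda_0$ so that $\omega=\iota_X\nu$ for a positive volume form $\nu$.

\subsection{Smoothing a minimal flow}\label{subsec-smoothing}

We use the following classical facts. A continuous flow without fixed points on a $3$-manifold has a flow box around each point \cite{Whitney1938}. A smooth structure given near a closed subset of a topological surface extends, after shrinking its domain, to the whole surface. A homeomorphism of smooth surfaces which is a diffeomorphism near a closed set is a uniform limit of diffeomorphisms which agree with it near that set. Homeomorphic smooth $3$-manifolds are diffeomorphic. See \cite{Moise1977,Munkres1960} for the last three.

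\begin{prop}\label{prop-model}
If $\mS^3$ carries a minimal continuous flow, then it carries a smooth vector field which satisfies Hypotheses~\ref{hyp-grid}, \ref{hyp-return} and \ref{hyp-volume}.
\end{prop}

\proof
Let $\vp_t$ be minimal. It has no fixed or periodic points, and each non-empty open set meets every sufficiently long orbit segment.

\emph{Step 1: a time function.}
After a linear change of time, there is a flow box $D\times[-7,15]$. Take a closed disc $D_1\subset\intr D$ and set $R=D_1\times[-1/2,1/2]$. Choose a finite continuous partition of unity $\{\rho_i\}$ and times $t_i$ such that each $\rho_i\circ\vp_{t_i}$ is supported in $\intr R$. The continuous function
$$F=-\sum_i\int_0^{t_i}\rho_i\circ\vp_s\,ds$$
has derivative $1-\sum\rho_i\circ\vp_{t_i}$ along the flow. This equals $1$ outside a compact set $R_0\subset\intr R$. Outside $R_0$, the level sets of $F$ project locally homeomorphically along the flow to the bases of flow boxes, so they are topological surfaces.

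\emph{Step 2: a smooth structure outside $R$.}
Call a smooth structure on an open subset of $\mS^3\setminus R_0$ \emph{adapted} if $F$ and the local flow are smooth for it. We claim that a neighborhood of $C=\mS^3\setminus\intr R$ has an adapted structure.

Let $a\in\mR$, and let $U$ be a relatively compact neighborhood of $C\cap F^{-1}(a)$ in the surface $F^{-1}(a)\setminus R_0$. For small $\e$, the flow embeds $U\times(-2\e,2\e)$ in $\mS^3\setminus R_0$, and the image contains $C\cap\{|F-a|\leq\e\}$. Suppose that an adapted structure is given near $C\cap\{F\leq a-\e\}$. It induces a smooth structure on $U$ near the projection of $C\cap F^{-1}(a-\e)$, which we extend to $U$. The product structure on $U\times(-2\e,2\e)$ agrees with the given one near $C\cap F^{-1}(a-\e)$. After shrinking neighborhoods, the two glue to an adapted structure near $C\cap\{F\leq a+\e\}$. Finitely many such steps cover the range of $F$.

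\emph{Step 3: regluing.}
The parts of the flow box below and above $R$ induce two smooth structures on $\intr D$, which agree outside $D_1$. On these parts $F=t+f_-(x)$ and $F=t+f_+(x)$ respectively, with $f_-=f_+$ outside $D_1$. Choose a smooth square $Q$ with $D_1\subset\intr Q$, and write $Q_-$ and $Q_+$ for $Q$ with the two structures. Identify $Q_-$ with $[0,m]^2$, where $m$ is so large that $D_1\subset\intr Q'$ and $f_\pm$ vary by less than $1/10$ on each unit square.

Choose smooth functions $\widetilde f_\pm$ on $Q_\pm$, within $1/10$ of $f_\pm$, and a diffeomorphism $h\colon Q_-\to Q_+$. We require that $\widetilde f_-=\widetilde f_+$ and $h=\mathrm{id}$ outside a compact subset of $\intr Q'$. The graphs $\{t=\pm1+\widetilde f_\pm-f_\pm\}$ over $Q$ are smooth transversals, because $F=\pm1+\widetilde f_\pm$ on them. Remove the region between them and glue in $Q_-\times[-1,1]$ with the field $\partial_t$. Attach the bottom by the identity, the top by $h$, and the side by the flow.

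We obtain a smooth manifold with a smooth vector field $X$. By the Alexander trick it is homeomorphic, hence diffeomorphic, to $\mS^3$. The inserted box extends to a flow box $B=Q\times[-6,6]$, in which $F=t+\widetilde f_-(x)$ for $t\leq-1$ and $F=t+\widetilde f_+(h(x))$ for $t\geq1$. Extend $F$ smoothly over $B$ so that (G1) holds. If $h$ is uniformly close to the identity, then (G2) holds as well.

\emph{Step 4: the return conditions.}
There is $L$ such that every $\vp$-segment of length $L$ crosses the grid. Let $V^+$ be a small smooth disc in a level set of $F$ around a point of $\intr D\times\{11\}$, and let $W$ be its flow box. The orbit of this point is not periodic. So if $V^+$ is small enough, an orbit which leaves $W$ does not return within time $L+1$. For any $V_0$, conditions (R1) and (R2) then hold for $\vp$.

These are open conditions on a compact family of segments of bounded length. Up to a bounded change of time, the orbits of $X$ are those of $\vp$ with a jump by $h$ at each passage through $B'$. Hence (R1) and (R2) hold for $X$ when $h$ is close enough to the identity.

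\emph{Step 5: an invariant volume.}
Now let $\vp_t$ denote the flow of $X$, and set $O=\intr V_0\times(-1,1)$. Choose non-negative $3$-forms $\nu_i$ with positive sum, and times $a_i<0<b_i$, such that $(\vp_{a_i})_*\nu_i$ and $(\vp_{b_i})_*\nu_i$ are supported in $O$. Then $\nu=\sum\int_{a_i}^{b_i}(\vp_t)_*\nu_i\,dt$ is a volume form, and $\iota_X\nu$ is closed outside a compact subset of $O$.

Near the bottom and the top of $\overline O$, the form $\iota_X\nu$ is the pullback of area forms $\mu_-$ and $\mu_+$ on $V_0$, which agree near $\partial V_0$. By Stokes' theorem on $\mS^3\setminus O$, they have the same integral. So $\mu_+-\mu_-=d\eta$, with $\eta$ supported in $\intr V_0$. Let $\omega=\iota_X\nu$ outside $O$, and $\omega=\mu_-+d(g(t)\eta)$ in $O$. This form is closed and is positive on each slice $V_0\times\{t\}$. In $O$, replace $X$ by the vector field in $\ker\omega$ on which $dt=1$. The set $W$ is still a flow box with the same coordinate $t$, and the first two hypotheses are unaffected.
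\endproof

From now on, $X$ denotes a vector field which satisfies the three hypotheses.

\section{Foliations with singular segments}\label{sec-singular}

Choose any point $z_q$ in the interior of each unit square $q$. Set $P=\{z_q\}$ and $\cH=P\times[-6,6]$. The freedom in this choice is essential, since it lets us place $\cH$ on any orbit segment which crosses the grid.

\begin{prop}\label{prop-singular}
Let $F'$ be a smooth function which equals $F$ near $B$ and satisfies $XF'>0$ outside $B$.
\begin{enumerate}
\item There is a smooth $1$-form $\sigma$ on $\mS^3\setminus\cH$ with $\sigma(X)>0$ and $\sigma\wedge d\sigma=0$, which equals $dF'$ outside $B$.
\item For either orientation of $\mS^3$, there is a positive contact form on $\mS^3\setminus\cH$ which is positive on $X$, and is as $C^0$-close to $dF'$ on $W$ as we wish.
\end{enumerate}
\end{prop}

\proof
(1) Let $\sigma_0=dF+(1-XF)\,dt$ on $B$, and $\sigma_0=dF'$ outside $B$. Then $\sigma_0(X)>0$, and $\sigma_0=dF$ on $B\setminus B'$.

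There is a smooth map $\pi\colon Q\setminus P\to Q$ of rank at most $1$ which sends each $q\setminus\{z_q\}$ into $q$. To obtain it, first push each punctured square into the $1/10$-neighborhood of its boundary, by a map which is the identity near that boundary. Then apply $k\times k$, where $k$ is smooth, non-decreasing, and equal to $j$ on $[j-1/5,j+1/5]$ for each integer $j$. Set $\Pi(x,t)=(\pi(x),t)$. As $\Pi$ has rank at most $2$, the form $\Pi^*\sigma_0$ is integrable, and $\Pi^*\sigma_0(X)=1$.

Let $Q''=[2,m-2]^2$ and $s=s_1(x)s_2(t)$, where $s_1,s_2$ take values in $[0,1]$. Here $s_1=1$ near $Q''$ and $s_1=0$ near $\partial Q$, while $s_2=1$ on $[-2,2]$, $s_2=0$ for $|t|\geq4$, and $|s_2'|\leq1$. Near $Q''\times[-1,1]$ put $\sigma=\Pi^*\sigma_0$. On the rest of $B$ put
$$\sigma=d\big((1-s)F+s\,F\circ\Pi\big).$$
If $p\notin Q''\times[-1,1]$, then $p$ and $\Pi(p)$ lie outside $B'$. So the two definitions agree where both apply, and by (G2) the second gives
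$$\sigma(X)=1+s_1s_2'\,(F\circ\Pi-F)>1/2.$$
This proves (1). Note that $\sigma$ is singular only on $P\times[-4,4]$, and that $d\sigma=0$ outside $Q''\times[-1,1]$.

(2) For small $\rho>0$, let $N$ be the union of the tubes $\{|x-z_q|<\rho,\ |t|<5\}$, and let $C=\mS^3\setminus N$. Write $\langle\sigma,\beta\rangle=\sigma\wedge d\beta+\beta\wedge d\sigma$. Then $\langle\sigma,\lambda_0\rangle>0$ wherever $d\sigma=0$.

Let $p\in C$ lie in $q\times[-1,1]$, with $q\subset Q''$. For $1\leq|t|\leq2$, the leaves over $q$ are level sets of $F\circ\Pi$. By (G2), a path in $q\setminus\{z_q\}$ therefore lifts to a path in the leaf of $p$ which stays in $\{|t|<3/2\}$. So $p$ is joined to $N$ by an embedded path in its leaf. Take coordinates $(u,v,w)$ near this path, with $u$ increasing along it, such that $\sigma=f\,dw$ and $dw\wedge du\wedge dv>0$. For $\beta_p=f\,g_1(u)g_2(v,w)\,dv$ we have
$$\langle\sigma,\beta_p\rangle=f^2g_1'g_2\;dw\wedge du\wedge dv .$$
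Choose bump functions $g_1,g_2\geq0$ so that this is positive at $p$, and so that $g_1$ decreases only inside $N$. By compactness, a finite sum $\beta=\lambda_0+\sum c_p\beta_p$ satisfies $\langle\sigma,\beta\rangle>0$ on $C$. For small $\e>0$, the form $\sigma+\e\beta$ is a positive contact form on $C$ and is positive on $X$.

It remains to shrink the tubes to their axes. In polar coordinates $(r,\phi)$ about $z_q$, put
$$\Psi(r,\phi,t)=\big(r+\rho\,s_3(t)\chi(r/\rho),\,\phi,\,t\big).$$
Here $\chi=1$ near $0$, $\chi=0$ on $[4,\infty)$ and $-1<\chi'\leq0$, while $s_3$ takes values in $[0,1]$, equals $1$ for $|t|\leq5$, and vanishes near $|t|=6$. Extended by the identity, $\Psi$ is an orientation-preserving local diffeomorphism $\mS^3\setminus\cH\to C$. We have $\Psi_*X=X$ except where $5<|t|<6$. There $\Psi_*X=X+O(\rho)$ and $\sigma=dF$. So if $\rho$, and then $\e$, is small, the form $\Psi^*(\sigma+\e\beta)$ has the required properties.
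\endproof

\section{The return graph}\label{sec-graph}

Fix an orientation of $\mS^3$. Let $V$ be a smooth closed disc with $V_0\subset\intr V$ and $V\subset\intr V^+$. It is co-oriented by $X$, so $V$ and $\partial V$ are oriented. A \emph{boundary segment} is an orbit segment whose endpoints lie on $\partial V$ and whose interior is disjoint from $V$.

\begin{lemma}\label{lem-bands}
We can choose $V$ so that the boundary segments form finitely many bands. The band with index $v$ runs from a closed arc $I_v\subset\partial V$ to a closed arc $J_v\subset\partial V$, and all of these arcs are pairwise disjoint. The flow maps $I_v$ to $J_v$ preserving the orientation, and maps the inner side of $I_v$ to the inner side of $J_v$.
\end{lemma}

\proof
By (R1), the segments which avoid $\intr V_0$ have bounded length and are not closed. So by transversality, a generic $V$ has finitely many boundary segments, their endpoints are all distinct, and along each of them the flow carries $\partial V$ to a curve which crosses $\partial V$ transversely. Near each terminal point, bend $\partial V$ so that it follows this curve for a short distance, in the direction which makes their orientations agree, and meets it nowhere else. Since the endpoints are distinct, no other boundary segments appear. The flow preserves the transverse orientation, so the inner sides correspond.
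\endproof

The \emph{return graph} $\G\subset\mS^3$ is the directed graph formed by $\partial V$ and the central orbit segment $e_v$ of each band. An \emph{inner loop} is an orbit segment from $\intr V$ to $\intr V$ whose interior is disjoint from $V$, closed up by an arc in $\intr V$. It is disjoint from $\G$, and its linking number with $\partial V$ is $1$.

The points of $\intr V$ whose first return to $V$ lies on $\partial V$ form, together with $\partial V$, a finite embedded graph. On each of the finitely many complementary components, the class of the inner loop in $H_1(\mS^3\setminus\G)$ is constant. Let $c_1,\dots,c_l$ be inner loops representing these classes. Let $\gamma_1,\dots,\gamma_k$ be the simple directed cycles of $\G$.

\begin{lemma}\label{lem-alternative}
One of the following holds.
\begin{itemize}
\item[(A)] There are numbers $m_i\geq0$ such that $\sum_i m_i\lk(c_i,\gamma_j)>0$ for all $j$.
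\item[(B)] There is a non-zero cycle $\gamma=\sum x_j\gamma_j$, with integers $x_j\geq0$, such that $\lk(c,\gamma)\leq0$ for every inner loop $c$.
\end{itemize}
\end{lemma}

\proof
Consider the cone spanned by the rows of the matrix $(\lk(c_i,\gamma_j))$. If it meets the open positive orthant, then (A) holds. Otherwise a hyperplane separates the two, and this gives a real solution of (B). The inequalities have integer coefficients, so there is an integer solution.
\endproof

\section{Global dynamics in case (A)}\label{sec-reeb}

\subsection{The twisted flow}

\begin{prop}\label{prop-reeb}
If (A) holds, there is a contact form on $\mS^3$ whose Reeb field is a positive multiple of a vector field $Y$ with $Y=X$ outside $V\times[-1,1]$ and $dt(Y)=1$ inside.
\end{prop}

\proof
Let $T^*$ be the union of the cylinder $\partial V\times[-1,1]$ and the bands. It deformation retracts onto $\G$.

Take a thin flow tube around the part of $c_i$ outside $V\times[-1,1]$. Close it up in $\intr V\times[-1,1]$ by a tube transverse to the slices, so that it is fibered by circles. Pulling back a bump form from its cross-section gives a closed $2$-form $\tau_i$, dual to $c_i$ and supported away from $T^*$. Outside $V\times[-1,1]$ it is a non-negative multiple of $\omega$, and inside it is non-negative on the slices.

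Write $\sum m_i\tau_i=d\lambda_1$. Then $\lambda_1$ is closed on a regular neighborhood $N$ of $T^*$, and $\int_{\gamma_j}\lambda_1>0$ for all $j$ by (A). A directed path decomposes into simple cycles and a path of bounded length. So there are $a,C_0>0$ such that
\begin{equation}\label{eq-paths}
\int_p\lambda_1\geq a|p|-C_0
\end{equation}
for every directed path $p$ in $\G$ with $|p|$ edges.

Let $A\subset V$ be a thin collar of $\partial V$ with $A\times[-1,1]\subset N$. By compactness, we may assume that each orbit segment from $A$ to $A$, with interior disjoint from $V$, lies in $N$ and is close to a band. Let $H\geq0$ be a smooth function on $V$ which equals a constant $n$ outside $A$ and vanishes near $\partial V$. On $A$ it is a non-increasing function of the outward collar coordinate. Define
$$\lambda=\lambda_1+\e\lambda_0+H\,g'(t)\,dt .$$
The form $d\lambda$ is a positive multiple of $\omega$ outside $V\times[-1,1]$, and is positive on the slices inside. Let $Y$ span its kernel, normalized as in the statement.

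On $(V\setminus A)\times[-1,1]$, the field $Y$ does not depend on $n$. On $A\times[-1,1]$, it is $\partial_t$ plus a field which turns the circles parallel to $\partial V$ in the positive direction. Call a passage of a $Y$-orbit through $V\times[-1,1]$ \emph{outer} if it lies in $A\times[-1,1]$, and \emph{inner} otherwise.

Consider a run of consecutive outer passages, together with the segments which join them. At each passage except the first and the last, the orbit arrives near some $J_v$, slides in the positive direction, and leaves near some $I_{v'}$. These arcs are disjoint. So, up to end pieces of bounded length, the run is homotopic in $N$ to a directed path $p$ in $\G$. The number of passages is at most $|p|+2$. The length of the run is at most $C_1(|p|+1)$, where $C_1$ does not depend on $\e$ or $n$.

By \eqref{eq-paths} we can fix $\e>0$ so that, along every run,
$$\int\lambda\geq\int(\lambda_1+\e\lambda_0)\geq a|p|/2-C_2 .$$
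An inner passage, with the two adjacent segments of $X$, contributes at least $n-C_3$. The constants $C_2$ and $C_3$ do not depend on $n$. Runs are separated by inner passages. Hence for large $n$, the integral of $\lambda$ along any $Y$-segment grows at least linearly with the number of passages.

The time between passages is bounded by (R1). So there is $L$ such that $\int\lambda>0$ along every $Y$-segment of duration $L$. The flow $\psi_t$ of $Y$ preserves $d\lambda$. Thus $\alpha=\frac1L\int_0^L\psi_t^*\lambda\,dt$ satisfies $d\alpha=d\lambda$ and $\alpha(Y)>0$, as required.
\endproof

\subsection{Unknotted orbits}

\begin{thm}[Hofer, Wysocki and Zehnder \cite{HWZ1996}]\label{thm-hwz}
Every Reeb vector field on $\mS^3$ has an unknotted periodic orbit.
\end{thm}

\begin{thm}[Novikov \cite{Novikov1965}]\label{thm-novikov}
If a smooth co-oriented codimension one foliation of a closed orientable $3$-manifold has a null-homotopic closed transversal, then it has a Reeb component. In particular, it has a compact leaf which meets no closed transversal.
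\end{thm}

\begin{prop}\label{prop-noA}
Alternative (A) does not hold.
\end{prop}

\proof
Suppose that it does. Let $K$ be an unknotted periodic orbit of the field $Y$ of Proposition~\ref{prop-reeb}. By (R1) and (R2), $K$ crosses the grid, so we can choose $P$ with $\cH\subset K$. Let $\sigma$ be given by Proposition~\ref{prop-singular}(1) with $F'=F$. Since $\sigma=dt$ on $W$, we have $\sigma(Y)>0$.

Take a thin tube $N_K=D^2\times\mS^1$ around $K$ whose circles $\{w\}\times\mS^1$ are vertical inside $B$ and $C^1$-close to $K$ outside $B$. The circles on $\partial N_K$ are then transverse to $\ker\sigma$. So $\sigma$ defines a foliation of $E=\mS^3\setminus\intr N_K$ which is transverse to $\partial E$, and every point of $\partial E$ lies on a closed transversal.

Along a passage of $K$ through $W$, we may add any number of meridian turns to one of these circles while keeping $t$ increasing. This gives a closed transversal on $\partial E$ whose linking number with $K$ is zero. As $K$ is unknotted, it is null-homotopic in $E$.

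Double $E$, using a collar swept out by a vector field tangent to the leaves. The doubled foliation is smooth, and by Theorem~\ref{thm-novikov} it has a compact leaf which meets no closed transversal. This leaf is disjoint from $\partial E$, so it lies in one copy of $E$. It is a closed surface in $\mS^3$ transverse to $Y$. The exact form $d\lambda$ is then an area form on it, which contradicts Stokes' theorem.
\endproof

\section{A transverse surface in case (B)}\label{sec-surface}

Let $\gamma$ be as in (B), and let $n_v\geq0$ be its multiplicity on $e_v$. Since $\lk(c_i,\partial V)=1$, some $n_v$ is positive. Put $u=-\lk(\cdot,\gamma)$, so that $u\geq0$ on all inner loops.

For each $v$ with $n_v>0$, take a smaller closed arc $I_v'\subset\intr I_v$ around the initial point of $e_v$, with image $J_v'$. Let $T$ be the union of the cylinder $\partial V\times[-1,1]$ and the bands over the arcs $I_v'$. It is a compact surface with corners, tangent to $X$, which contains $\gamma$.

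Near $\partial V$ choose coordinates $(x,y)$ on $V^+$, with $x\in\mR/\mZ$ increasing along $\partial V$ and $V=\{y\leq0\}$. By Lemma~\ref{lem-bands}, we can arrange that the flow from a neighborhood of $I_v'$ to a neighborhood of $J_v'$ has the form $(x,y)\mapsto(x'(x),y)$. Extend the coordinates along the flow. Then $T$ has an \emph{outer side} $y>0$ and an \emph{inner side} $y<0$.

\subsection{The model near $T$}

Choose smooth non-increasing functions $\psi_+,\psi_-\colon\mR\to\mR$ of the lifted coordinate $x$ as follows.
\begin{itemize}
\item The function $\psi_+$ drops by $n_v$ in the interior of each lift of $I_v'$. Near all other points it is constant, with an integer value.
\item The function $\psi_-$ does the same for the arcs $J_v'$, and $\psi_-(x'(x))-\psi_+(x)$ is constant on each $I_v'$.
\item Outside these arcs, $\psi_+-\psi_-$ is the multiplicity of $\gamma$ on $\partial V$.
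\end{itemize}
This is possible because $\gamma$ is a cycle, and it gives $\psi_+\geq\psi_-$ everywhere. Let $w_v\geq0$ be the value of $u$ on an inner loop which runs along the inner side of the band $v$.

On a thin neighborhood of $T\cup V$, with $T$ removed, define $\theta_0$ with values in $\mR/\mZ$ as follows. Along a band, $t$ denotes the time since leaving $V$.
\begin{equation}\label{eq-model}
\theta_0=\begin{cases}
0 & \text{near $\intr V$ and on the inner side of the cylinder,}\\
(1-g(t))\psi_-(x)+g(t)\psi_+(x) & \text{on the outer side of the cylinder,}\\
w_v\,g(t-2) & \text{on the inner side of the band $v$,}\\
\psi_+(x)+w_v\,g(t-2) & \text{on the outer side of the band $v$.}
\end{cases}
\end{equation}
Modulo $\mZ$, these formulas agree on their overlaps and around $\partial T$. Near $\partial T$ the function $\theta_0$ depends only on $t$. Also $X\theta_0\geq0$.

\begin{lemma}\label{lem-theta}
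There is a smooth map $\theta\colon\mS^3\setminus T\to\mR/\mZ$ with $X\theta\geq0$ which equals $\theta_0$ near $T\cup V$.
\end{lemma}

\proof
The first homology of the domain of $\theta_0$ is generated by the meridians of the arcs of $\partial V$ and the inner loops along the bands. Indeed, the meridian of a band is a difference of two such meridians. Take a meridian which goes up the outer side of the cylinder and down the inner side. On it, both $d\theta_0$ and $u$ give the multiplicity of $\gamma$. On the inner loop along the band $v$, both give $w_v$. So, after shrinking its domain, $\theta_0$ extends smoothly to $\mS^3\setminus T$ in the class $u$.

Let $s$ be an orbit segment from $\intr V$ to $\intr V$ whose interior is disjoint from $\intr V$. Consider one of the finitely many components of $s\setminus(T\cup V)$. Near its two ends $\theta_0=0$. We claim that the integral of $d\theta_0$ along it is non-negative.

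This integral does not change if we move the arc slightly. We can move it so that its extension by the flow starts and ends in $\intr V$. This is clear if at most one end lies on the cylinder. If both do, the arc is part of a boundary segment, and we use the matching of the inner sides in Lemma~\ref{lem-bands}. Since $\theta_0=0$ near $\intr V$ and on the inner side of the cylinder, the integral is the value of $u$ on an inner loop. This proves the claim.

Hence there is a thin flow tube $U_s$ around $s$, with both ends in $\intr V$, and a smooth real function $f_s$ on $U_s$, vanishing near $T\cup V$, such that $X(\theta_0+f_s)\geq0$ on $U_s\setminus T$. To obtain $f_s$, replace $\theta_0$ along each of the above arcs by a non-decreasing function of time with the same increment.

Let $\chi_s\geq0$ be a bump function on the bottom of $U_s$ which is positive on $s$. Extend it to $U_s$ along the orbits, and by zero elsewhere. On $\mS^3\setminus V$ it is smooth and $X\chi_s=0$. Every point of $\mS^3\setminus V$ lies on the first return segment of a point of the compact disc $V$. So finitely many of the $\chi_s$ have a positive sum on $\mS^3\setminus V$. Dividing by this sum gives a partition of unity $\{\rho_s\}$ on $\mS^3\setminus V$ with $X\rho_s=0$. Then $\theta=\theta_0+\sum\rho_sf_s$ satisfies
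$$X\theta=\sum\rho_s\,X(\theta_0+f_s)\geq0 .$$
\endproof

\subsection{The surface and its boundary}

Let $N_T$ be a thin closed regular neighborhood of $T$ with smooth boundary, near which $\theta=\theta_0$. We take it to be a union of orbit segments outside $W$. We also take it to have the form $\{|y|\leq\rho\}$, except near $\partial T$, where $\theta$ depends only on $t$. Let $c\neq0$ be a regular value of $\theta$ and of $\theta|\partial N_T$. Then
$$S=\theta^{-1}(c)\setminus\intr N_T$$
is a compact surface, co-oriented by $d\theta$.

\emph{For the rest of this section and in Section~\ref{subsec-shear}, we reverse the orientation of $\mS^3$}, and we orient $S$ and $\partial S$ accordingly.

\begin{lemma}\label{lem-boundary}
Outside $W$, the curve $\partial S$ consists of forward orbit segments, and at least one of them runs from the top of $W$ to the bottom of $W$. There is a function $F'$ as in Proposition~\ref{prop-singular} such that $dF'>0$ along $\partial S\cap W$.
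\end{lemma}

\proof
On the outer side of $T$, the curve $\partial S$ is a level curve of \eqref{eq-model} in the coordinates $(x,t)$. Its direction is $\pm(\partial_t\theta,-\partial_x\theta)$, with one sign on the whole outer side. To find the sign, compare with a horizontal annulus outside $V$, co-oriented upwards. For the original orientation of $\mS^3$, its inner boundary runs in the direction of decreasing $x$. So after the reversal the sign is $+$.

Since $\partial_x\theta\leq0$, the coordinate $t$ is non-decreasing along $\partial S$ on the outer side. On the rest of $\partial N_T$, the function $\theta$ depends only on $t$, so $t$ is constant along $\partial S$ there. Outside $W$, the curve $\partial S$ lies on the outer sides of the bands, where $\theta=\psi_+(x)$ takes every value. This proves the first assertion.

The coordinate $t$ is not constant on any component of $\partial S$. Such a component would run across the outer side of a band or around the outer side of the cylinder, and along these $\theta$ changes by $-n_v$ or by $-\sum n_v$. So the points of $\partial S$ where $dt$ vanishes on the tangent form a compact subset of $\intr W$ which contains no component. Choose a smooth function $f$ supported in $\intr W$ whose derivative along $\partial S$ is positive on this set. Then $F'=F+\e f$ works for small $\e>0$.
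\endproof

\section{Contact structures}\label{sec-contact}

\subsection{Shearing along the surface}\label{subsec-shear}

\begin{prop}\label{prop-contact}
If (B) holds, there is a contact form $\alpha$ on $\mS^3$ with $\alpha(X)>0$ which is positive for the reversed orientation.
\end{prop}

The proof occupies this subsection. Choose a coordinate $r\in[0,3]$ on a thin collar of $\partial N_T$ outside $N_T$, with $r=3$ on $\partial N_T$, and with $Xr=0$ outside $W$. For $\theta$ near $c$, orient the curves on which $r$ and $\theta$ are constant in the same way as $\partial S$. By Lemma~\ref{lem-boundary}, if the collar is thin, these curves are forward orbit segments outside $W$, and $dF'>0$ along them inside $W$.

By (R2), the curve $\{r=2,\ \theta=c\}$ contains an orbit segment which crosses the grid. Choose $P$ so that $\cH$ lies in this segment. Let $\sigma$ be a positive contact form on $\mS^3\setminus\cH$ as in Proposition~\ref{prop-singular}(2), so close to $dF'$ on $W$ that it is positive on all of the above curves.

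Identify a thin layer $\{|\theta-c|\leq\eta\}\setminus\intr N_T$ with $S\times[-\eta,\eta]$. Let $\Omega$ be a positive area form on its levels. Define a vector field $Z$ tangent to the levels by requiring that $\iota_Z\Omega$ be the restriction of $\sigma$. Then $Zr>0$ in the collar. Let $S_0=S\setminus\{r>1\}$, which is disjoint from $\cH$.

\begin{lemma}\label{lem-giroux}
After a $C^\infty$-small perturbation of $\sigma$ near $S_0$, the following holds. There are finitely many disjoint open annuli in $\intr S_0$, with $Z$ pointing into them along their boundaries, whose complement $S_1\subset S_0$ carries a positive function $h_0$ with
\begin{equation}\label{eq-super}
h_0\dv Z-Zh_0>0 .
\end{equation}
\end{lemma}

\proof
At a zero of $Z$ we have $\sigma=b\,d\theta$ for some number $b$. Since $\sigma(X)>0$ and $X\theta\geq0$, this number is positive. The contact condition then gives $\dv Z>0$ there.

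The field $Z$ points outwards along $\partial S_0$. Cap off the boundary circles by discs containing sinks, and apply Peixoto's theorem that Morse--Smale fields are dense on closed orientable surfaces \cite{Peixoto1962}. After a small perturbation of $\sigma$, we may thus assume that $Z$ is Morse--Smale on $S_0$.

Remove small annuli around the attracting closed orbits. The rest, $S_1$, is invariant under the backward flow $Z_{-s}$. Its invariant measures are carried by zeros and by repelling closed orbits, so $\dv Z$ has positive integral for each of them. Hence for large $L$, the average $\frac1L\int_0^L(\dv Z)\circ Z_{-s}\,ds$ is positive on $S_1$. This average equals $\dv Z-Z\log h_0$, where
$$\log h_0=\frac1L\int_0^L\!\!\int_0^s(\dv Z)\circ Z_{-s'}\,ds'\,ds .$$
\endproof

Extend $h_0$ to a positive function on the layer. Decrease $\eta$ so that \eqref{eq-super} holds on $S_1\times[-\eta,\eta]$. We may also assume that there is a cutoff function $k_1\geq0$ with $Zk_1\leq0$ on all levels, which vanishes near the closed annuli and equals $1$ outside a small neighborhood of them.

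Only now do we remove the singularities of $\sigma$. Let $N_1$ be a compact neighborhood of $\cH$, disjoint from $W$ and contained in $\{|\theta-c|<\eta/2,\ |r-2|<1/2\}$. Inside $N_1$, interpolate convexly between $\sigma$ and the form $\sigma_0$ from Section~\ref{sec-singular}, so as to obtain a smooth form on $\mS^3$. We still call it $\sigma$. It is positive on $X$, and it is a positive contact form outside the interior of $N_1$. The inequality $Zr>0$ persists in the collar, because in $N_1$ the curves on which $r$ and $\theta$ are constant are orbit segments.

Let $k_2(r)\geq0$ be non-increasing, equal to $1$ near $r=0$, positive for $r\leq5/2$ and zero near $r=3$, with $k_2'\leq-\Lambda k_2$ for $r\geq1$. Extend it by $1$ outside the collar, and put $h=h_0k_1k_2$. If $\Lambda$ is large, then
\begin{equation}\label{eq-h}
h\dv Z-Zh\geq0\ \text{ on the layer},\qquad h\dv Z-Zh>0\ \text{ on }N_1 .
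\end{equation}

Choose a function $b(\theta)\geq0$ which is supported in $|\theta-c|<\eta$ and is positive for $|\theta-c|\leq\eta/2$. The form $\mu=h\,b(\theta)\,d\theta$ extends by zero to a smooth form on $\mS^3$, with $\mu(X)\geq0$ and $\mu\wedge d\mu=0$. On each level, $d\sigma=(\dv Z)\,\Omega$ and $\sigma\wedge dh=-(Zh)\,\Omega$. So for $\alpha=\sigma+\kappa\mu$ we get
$$\alpha\wedge d\alpha=\sigma\wedge d\sigma+\kappa\,b(\theta)\,(h\dv Z-Zh)\;d\theta\wedge\Omega .$$
By \eqref{eq-h}, this is positive everywhere when $\kappa$ is large. Also $\alpha(X)\geq\sigma(X)>0$. This proves Proposition~\ref{prop-contact}. \qed

\subsection{Proofs of the main results}

A compact connected symplectic $4$-manifold has \emph{weakly convex boundary} if its oriented boundary carries a positive contact structure on which the symplectic form is positive. The following is the case of $\mS^3$ in \cite[Theorem~1.4]{OS2004}.

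\begin{thm}[Ozsv\'ath and Szab\'o]\label{thm-os}
If a compact connected symplectic $4$-manifold has weakly convex boundary, and one boundary component is $\mS^3$, then its boundary is connected.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm-main2}]
Suppose that $X$ satisfies the three hypotheses, which do not involve an orientation. For each orientation of $\mS^3$, Lemma~\ref{lem-alternative} and Proposition~\ref{prop-noA} show that (B) holds. Proposition~\ref{prop-contact} then gives a contact form which is positive for the other orientation. So, having fixed an orientation, we obtain forms $\alpha_+$ and $\alpha_-$ with
$$\alpha_\pm(X)>0,\qquad \alpha_+\wedge d\alpha_+>0,\qquad \alpha_-\wedge d\alpha_-<0 .$$
In particular $\alpha_\pm\wedge\omega>0$. For small $\e>0$, the form $\omega+d(s\alpha_+)$ is symplectic on $[-\e,\e]\times\mS^3$, where $s$ is the first coordinate. The forms $\alpha_+$ on $\{s=\e\}$ and $-\alpha_-$ on $\{s=-\e\}$ are positive contact forms for the boundary orientation, and the symplectic form is positive on their oriented kernels. This contradicts Theorem~\ref{thm-os}.
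\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main1}]
Combine Proposition~\ref{prop-model} with Theorem~\ref{thm-main2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
A subset of $M$ of dimension $3$ has non-empty interior, and a minimal set with non-empty interior is open, hence equal to $M$. So it suffices to show that $M$ has no minimal flow. By Perelman's theorem, the universal cover of $M$ is $\mS^3$ \cite{MT2007}. Lift a minimal flow to $\mS^3$, and take a minimal set of the lift. It projects onto $M$, so its finitely many translates cover $\mS^3$. They are closed, and any two are equal or disjoint. Hence the lifted flow is minimal, contrary to Theorem~\ref{thm-main1}.
\end{proof}

\end{document}
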